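\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathtools,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=28mm]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\def\Z{{\bf Z}}\def\Q{{\bf Q}}\def\R{{\bf R}}\def\C{{\bf C}}\def\HH{{\bf H}}
\def\cH{\mathscr H}\def\cJ{\mathscr J}\def\cM{\mathscr M}\def\cO{\mathscr O}\def\cX{\mathscr X}
\def\fff{\mathsf f}\def\eps{\varepsilon}\def\phi{\varphi}
\def\hk{hyper-K\"ahler}
\DeclareMathOperator{\Hess}{Hess}\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\diam}{diam}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\def\Im{\mathop{\rm Im}\nolimits}\def\Re{\mathop{\rm Re}\nolimits}

\newtheorem{lemm}{Lemma}[section]
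\newtheorem{theo}[lemm]{Theorem}
\newtheorem{coro}[lemm]{Corollary}
\newtheorem{prop}[lemm]{Proposition}
\theoremstyle{remark}
\newtheorem{rema}[lemm]{Remark}
\newtheorem{conj}[lemm]{Conjecture}

\title[Finiteness of hyper-K\"ahler manifolds]{Bounding Ricci-flat metrics and finiteness of hyper-K\"ahler manifolds with $b_2\ge4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in each dimension, compact hyper-K\"ahler manifolds with $b_2\ge4$ fall into finitely many deformation types. The new case is that of an anisotropic Beauville--Bogomolov form, where no deformation has a Lagrangian fibration.

In that case, we produce a Ricci-flat metric of volume one whose diameter and curvature are bounded in terms of the dimension. We show that both are controlled by a quaternionic Monge--Amp\`ere energy attached to the curvature tensor. This energy satisfies a differential inequality on the moduli space of metrics, whose source term we bound by intersection theory on families over Shimura curves.
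\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By a \hk\ manifold, we mean a compact simply connected K\"ahler manifold $X$ for which $H^0(X,\Omega^2_X)$ is spanned by a symplectic form. Its dimension is $2n$, and $H^2(X,\Z)$ carries the Beauville--Bogomolov form $q_X$, of signature $(3,b_2(X)-3)$. The basic qualitative problem in their classification is the following.

\begin{conj}\label{conj}
In each dimension, there are finitely many deformation types of \hk\ manifolds.
\end{conj}

Huybrechts proved finiteness once the degree-$2n$ form on $H^2(X,\Z)$ is fixed (\cite{Hu2}). Later progress has come from isotropic classes. Debarre, Huybrechts, Macr\`i, and Voisin used them to characterize fourfolds of $\mathrm{K3}^{[2]}$ type and, following Kamenova, to obtain finiteness under numerical hypotheses (\cite[Section~9]{DHMV}). Engel, Filipazzi, Greer, Mauri, and Svaldi proved that Lagrangian fibered manifolds of a given dimension form finitely many deformation types (\cite{EFGMS}). The SYZ conjecture, recently proved by Engel and Mauri (\cite[Theorem~1.2]{EM}) and in \cite{OA}, gives a Lagrangian fibration on some deformation of $X$ whenever $q_X$ represents zero. Together, these works give the following.

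\begin{theo}[\cite{EFGMS,EM,OA}]\label{thm:known}
In each dimension, there are finitely many deformation types of \hk\ manifolds $X$ such that $q_X$ is isotropic over $\Q$.
\end{theo}

By Meyer's theorem, this covers $b_2\ge5$. Much more is now known in that range: see \cite{FWZ}, and \cite{JS}, where a complete classification is announced (we use neither). All these arguments start from a Lagrangian fibration. They say nothing when $q_X$ is anisotropic, since then no deformation of $X$ has one. Our main result removes the isotropy assumption as soon as $b_2>3$, that is, as soon as the Ricci-flat metric has deformations other than rescalings.

\begin{theo}\label{thm:main}
In each dimension, there are finitely many deformation types of \hk\ manifolds with $b_2\ge4$.
\end{theo}

\begin{coro}
In each dimension, \hk\ manifolds with $b_2\ge4$ have only finitely many Beauville--Bogomolov lattices, Fujiki constants, and Riemann--Roch polynomials. Among them, at most finitely many deformation types contain no Lagrangian fibered member, and so contradict \cite[Conjecture~1.1]{DHMV}.
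\end{coro}

We do not settle Conjecture~\ref{conj} for $b_2=3$, and we do not decide whether manifolds with $b_2=4$ exist.

Let us describe the proof. The curvature $R$ of a \hk\ metric $g$ defines a semipositive form $\Theta(v,v)=|R(v,\cdot)|^2$. In quaternionic potential theory, it plays the role of a K\"ahler form cohomologous to a multiple of $g$. It therefore has a Monge--Amp\`ere energy $\cJ(g)\ge0$, defined in Section~\ref{sec:energy}. This single number controls the metric, with no assumption on $b_2$.

\begin{theo}\label{thm:geometry}
Let $g$ be a Ricci-flat K\"ahler metric of volume one on a \hk\ manifold of dimension $2n$. If $\cJ(g)\le\Lambda$, the diameter and the sectional curvatures of $g$ are bounded in terms of $n$ and $\Lambda$.
\end{theo}

When $b_2(X)=4$ and $q_X$ is anisotropic, the metrics of volume one are parametrized by the complement of a countable set in a compact hyperbolic $3$-manifold $M$. The volume of $M$ is unknown, but we can bound the energy on average.

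\begin{theo}\label{thm:mean}
Let $X$ be a \hk\ manifold of dimension $2n$ with $b_2(X)=4$ and $q_X$ anisotropic. The mean value of $\cJ$ on $M$ is bounded in terms of $n$.
\end{theo}

Theorem~\ref{thm:main} then follows from Cheeger's finiteness theorem. The proof of Theorem~\ref{thm:mean} has two steps.
\begin{itemize}
\item In Section~\ref{sec:variation}, we prove $\Delta\cJ+\cJ\le\rho^ne$, where $\rho$ is a bounded constant and $e$ is an explicit function. The point is that the universal family becomes hypercomplex after pullback to an open subset of the quaternions, and that $\Theta$ extends to it semipositively.
\item The integral of $e$ over a Shimura curve in $M$ is at most an intersection number $c_2\cdot H^{2n-1}$ on the total space of a family over that curve. We bound this number in Section~\ref{sec:curves}, using the lower bound for Seshadri constants proved in Section~\ref{sec:seshadri}. Since Shimura curves equidistribute, this bounds the mean value of $e$.
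\end{itemize}
Theorems~\ref{thm:main} and~\ref{thm:mean} are proved together in Section~\ref{sec:proofs}, by induction on $n$.

Several ideas come from elsewhere. The form $\Theta$ is the simplest Rozansky--Witten form (\cite{RW,Ka,HS}), and the quaternionic calculus is that of Alesker and Verbitsky (\cite{AV}). We use $\cJ$ in the way Margulis functions are used in homogeneous dynamics (\cite{EMM}). Section~\ref{sec:curves} combines Viehweg's positivity method (\cite{Vi}) with Donaldson's functional, as in Moriwaki's work on Bogomolov inequalities (\cite{Mo}). The transfer of Seshadri bounds from very general complex structures to special ones by density appears in \cite{EV}.

\section{Review of hyper-K\"ahler metrics}

A \hk\ structure on $X$ consists of a metric $g$ and parallel complex structures $I_1,I_2,I_3=I_1I_2$. We set $I_0=1$, $\omega_i=g(I_i\cdot,\cdot)$, and $\sigma=\omega_2+i\omega_3$. Complex notions refer to $I_1$, and $d^c\phi=-d\phi\circ I_1$. The Laplacian is $\Delta=\tr\Hess$. Skew-Hermitian endomorphisms have norm $|A|^2=-\tr_\C A^2$. Unless otherwise stated, $c$ and $C$ denote positive constants depending only on $n$.

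\subsection{Quaternionic Hermitian forms}
We recall some facts from \cite{AV,Ve3}. On a hypercomplex manifold of real dimension $4m$, a \emph{Hermitian form} is a symmetric $2$-tensor $S$ invariant under the $I_i$. It is \emph{closed} if the $(2,0)$-form $\Omega_S=S(I_2\cdot,\cdot)+iS(I_3\cdot,\cdot)$ is $\partial$-closed. A function $\phi$ defines a closed Hermitian form by
\[
D\phi(v,v)=dd^c\phi(v,I_1v)+dd^c\phi(I_2v,I_3v).
\]
Given a positive definite Hermitian form $g$, the mixed discriminant is defined by
\[
\Omega_{S_1}\wedge\dots\wedge\Omega_{S_m}=[S_1,\dots,S_m]\,\Omega_g^m.
\]
It is nonnegative when all the $S_i$ are semipositive. Exponents denote repeated entries. Thus $[S^m]$ is the product of the $m$ quaternionic eigenvalues of $S$, and $[S,g^{m-1}]=\frac1{4m}\tr_gS$.

Assume that $\Omega_g^m$ is holomorphic, that the $S_i$ are closed, and that $\phi$ or $\psi$ has compact support. Then, for the Riemannian measure,
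\begin{equation}\label{ibp}
\int\phi\,[D\psi,S_2,\dots,S_m]=-\int[d\phi*d\psi,S_2,\dots,S_m],
\end{equation}
where $(d\phi*d\psi)(v,v)=\sum_{i=0}^3d\phi(I_iv)\,d\psi(I_iv)$.

On a \hk\ manifold, $D\phi(v,v)=\sum_{i=0}^3\Hess\phi(I_iv,I_iv)$. By the $\partial\partial_J$-lemma and $h^{2,0}=1$, every closed Hermitian form is $\rho g+Dw$ for a constant $\rho$ and a function $w$. Since the $\omega_i$ are coclosed,
\begin{equation}\label{orth}
\text{the four spaces }I_i\nabla C^\infty(X),\ 0\le i\le3,\text{ are pairwise $L^2$-orthogonal.}
\end{equation}

\begin{lemm}\label{lem:comparison}
On a \hk\ manifold, $D$ commutes with the rough Laplacian. If $r$ is the distance to a point, then $D(r^2)\le8g$ in the barrier and distribution senses.
\end{lemm}

\begin{proof}
For all vectors $v,y$, the Bianchi identity gives
\[
\sum_{i=0}^3R(I_iv,y,y,I_iv)=R(v,I_1v,I_1y,y)+R(I_2v,I_1I_2v,I_1y,y).
\]
This vanishes, because $R$ is $I_2$-invariant and $I_1I_2=-I_2I_1$. Hence the curvature term in $\Delta\Hess\phi-\Hess\Delta\phi$ disappears after summing over the $I_iv$. So does the curvature term in the second variation formula for the four fields $(s/r)I_iv(s)$, where $v(s)$ is parallel along a minimizing geodesic.
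\end{proof}

\subsection{The curvature form and its energy}\label{sec:energy}
We will need the next lemma for families as well as for a single manifold.

\begin{lemm}\label{lem:theta}
Let $\cM\to U$ be a triholomorphic submersion of hypercomplex manifolds, with vertical bundle $V$. Let $g$ be a fiberwise \hk\ metric whose relative form $\sigma$ is holomorphic, and let $F$ be the Chern curvature of $(V,I_1,g)$. Assume $F(I_iv,I_iy)=F(v,y)$ for all $i$, all $v\in T\cM$, and all $y\in V$. If $(e_a)$ is an orthonormal frame of $V$, then
\[
\Theta(v,v)=\sum_a|F(v,e_a)|^2
\]
is a closed semipositive Hermitian form on $\cM$.
\end{lemm}

\begin{proof}
Only closedness needs proof. Restriction of $F$ gives a $\bar\partial$-closed $(0,1)$-form with values in $V^*\otimes\End V$. Contract its square with the trace form and with the holomorphic bivector $\sigma^{-1}$, which is a multiple of $\sum_ae_a\otimes(I_2-iI_3)e_a$. The result is $\bar\partial$-closed. By the invariance of $F$, it is a nonzero constant multiple of $\overline\Omega_\Theta$.
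\end{proof}

Taking $U$ to be a point, we may write
\begin{equation}\label{potential}
\Theta=\rho g+Dw,\qquad\int_Xw=0,\qquad\text{so that}\quad|R|^2\coloneqq\tr_g\Theta=4n\rho+4\Delta w.
\end{equation}
Hitchin and Sawon proved that $\rho^n\Vol(X)$ is a positive multiple, depending only on $n$, of $\int_X\td^{1/2}(X)$ (\cite{HS}). This positive rational number has bounded denominator, and it is at most $1$ by \cite{Ji}. Therefore,
\begin{equation}\label{rho}
c\le\rho^n\Vol(X)\le C,
\end{equation}
and $\rho^n\Vol(X)$ is invariant under deformation and rescaling.

For a $C^2$ function $\phi$ with $\rho g+D\phi\ge0$, set
\[
E(\phi)=\frac1{n+1}\sum_{j=0}^n\int_X\phi\,[(\rho g+D\phi)^j,(\rho g)^{n-j}].
\]
By \eqref{ibp}, the differential of $E$ is the measure $[(\rho g+D\phi)^n]$, so $E$ is nondecreasing. When $\Vol(X)=1$, we define the \emph{energy} of $g$ by
\[
\cJ(g)=-E(w).
\]
By \eqref{ibp} again, the terms in the sum defining $E(w)$ decrease with $j$. The first two are $0$ and $-\frac1n\rho^{n-1}\int|\nabla w|^2$, hence
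\begin{equation}\label{dirichlet}
\cJ(g)\ge\frac{\rho^{n-1}}{n+1}\int_X|\nabla w|^2\ge0.
\end{equation}

\subsection{Periods when $b_2=4$}\label{sec:periods}
Assume that $b_2(X)=4$ and that $q_X$ is anisotropic. Let $q$ be the positive multiple of $q_X$ such that $\int_X\alpha^{2n}=(2n)!\,q(\alpha)^n$. Let $\cH$ be the hyperbolic $3$-space of negative lines $t\subset H^2(X,\R)$.

Fix a connected component $\mathfrak M$ of the space of marked deformations of $X$. We use the following standard facts (\cite{Hu1,Ve4,Ma}):
\begin{itemize}
\item the period map of $\mathfrak M$ is surjective;
\item two points of $\mathfrak M$ with the same period and a common K\"ahler class are isomorphic;
\item when the Picard group is trivial, the K\"ahler cone is the positive cone;
\item the stabilizer of $\mathfrak M$ has finite index in $O(H^2(X,\Z))$.
\end{itemize}
Let $\Gamma\subset G\coloneqq\SO^0(q)$ be a torsion-free subgroup of finite index of this stabilizer. Since $q_X$ is anisotropic, $M\coloneqq\Gamma\backslash\cH$ is compact.

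Let $\cH^\circ$ be the set of $t$ such that $t^\perp$ is spanned by the classes $[\omega_i]$ of a \hk\ structure of volume one in $\mathfrak M$. The metric $g_t$ is then unique up to isometry. By the local Torelli theorem and Yau's theorem, $\cH^\circ$ is open and $g_t$ locally varies smoothly. If the line $t$ is irrational, a very general period in $t^\perp\otimes\C$ has trivial Picard group, so $t\in\cH^\circ$. Thus $\cJ$ is a smooth function on $M^\circ\coloneqq\Gamma\backslash\cH^\circ$, whose complement is compact and countable. We identify $G$ with the space of suitably oriented orthonormal triples $([\omega_1],[\omega_2],[\omega_3])$.

For $h$ with $q(h)=1$, the triples with $[\omega_1]=h$ form an orbit of $\SO^0(2,1)$. It lies over the hyperbolic plane $\cH_h=\{t\perp h\}$, which is a period domain for classes $[\sigma]\perp h$. When the line $\R h$ is rational, the quotient $\Sigma_h$ of $\cH_h$ by the stabilizer of $h$ in $\Gamma$ is a compact Riemann surface, which we call a \emph{Shimura curve}.

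\section{The energy controls the metric}

We prove Theorem~\ref{thm:geometry}. In this section, $\Vol(X)=1$, $\cJ(g)\le\Lambda$, and constants may also depend on $\Lambda$. We use the standard estimates for manifolds of nonnegative Ricci curvature (\cite{SY}).

\subsection{The diameter}
Let $\Delta f=-\lambda f$, where $\lambda$ is the first nonzero eigenvalue. By Cheng's inequality $\lambda\le C\diam(X)^{-2}$, it suffices to bound $\lambda$ from below. We may assume $\lambda\le1$.

The Li--Yau estimate $|\nabla f|^2\le C\lambda\|f\|_\infty^2$ shows that $|f|\ge\frac12\|f\|_\infty$ on a ball of radius $c\diam(X)$. This ball has volume at least $c$. Normalizing $\|\nabla f\|_\infty=1$, we get $\|\nabla f\|_2\ge c$.

Set $Q=\Hess f$. Then $\|Q\|_2^2=\lambda\|\nabla f\|_2^2\le\lambda$, and integration by parts gives $\|Q\|_4^2\le C\|\nabla Q\|_2$. By Bochner's formula and $\|R\|_2\le C$,
\[
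\|\nabla Q\|_2^2\le\lambda^2+C\int|R||Q|^2\le1+C\|\nabla Q\|_2.
\]
So $\|\nabla Q\|_2$ and $\|Q\|_4$ are bounded. From \eqref{potential} and \eqref{dirichlet}, we get
\[
\int|R|^2|Q|\le C+4\|\nabla w\|_2\|\nabla Q\|_2\le C,\qquad\int|Q|^3\le\|Q\|_2\|Q\|_4^2\le C\lambda^{1/2}.
\]
By the Ricci identity, $R(\cdot,\cdot)\nabla f$ is the antisymmetrization of $\nabla Q$. Since $R$ is divergence-free, integration by parts and the Cauchy--Schwarz inequality give
\[
\int\Theta(\nabla f,\nabla f)\le C\int|R||Q|^2\le C\lambda^{1/4}.
\]
On the other hand, \eqref{potential} and one more integration by parts give
\[
\int\Theta(\nabla f,\nabla f)\ge\rho\|\nabla f\|_2^2-C\|\nabla w\|_2\|Q\|_2\ge c-C\lambda^{1/2}.
\]
Hence $\lambda\ge c$ and $\diam(X)\le C$.

It follows that balls of radius $a\le1$ have volume at least $ca^{4n}$. Moreover, the Green function of a Ricci-flat metric of volume one is at least $-C\diam(X)^2$ (\cite[Theorem~3.2]{BM}). As $\Delta w\ge-n\rho$, we obtain $w\le C$.

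\subsection{The curvature}
Let $x$ be a point where $|R|$ attains its maximum $s^{-2}$, and let $r$ be the distance to $x$. We must bound $s$ from below, so we assume that it is small. We first show that $w$ has a pole at $x$, down to the scale $s$.

\begin{lemm}\label{lem:pole}
There is a constant $A>0$ such that $w\le C-A\max(r,s)^{-2}$.
\end{lemm}

\begin{proof}
Since $g$ is Ricci-flat, $|\nabla R|\le Cs^{-3}$. So $\Delta w\ge cs^{-4}$ on $B(x,2s_1)$, where $s_1$ is a small constant multiple of $s$. As $\Delta r^2\le8n$, the function $w-cs^{-4}r^2$ is subharmonic there, for a smaller $c$. Setting $W(a)=\max_{r=a}w$, we obtain
\[
W(2s_1)\ge W(s_1)+cs^{-2},\qquad w\le W(2s_1)\ \text{ on }B(x,2s_1).
\]

Let $\phi(a)=-Aa^{-2}-\rho a^2/4$. Choose the constant $A$ so small that $W-\phi$ is larger at $2s_1$ than at $s_1$. Then choose a small constant $a_0$ such that $\phi'>0$ on $(0,a_0]$. For $0<r<a_0$, Lemma~\ref{lem:comparison} gives, in the barrier sense,
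\[
D(\phi(r))(\nabla r,\nabla r)\le\phi''+3\phi'/r=-2\rho.
\]
Since $Dw\ge-\rho g$, the function $w-\phi(r)$ has no local maximum in this region. Its maximum on $\{s_1\le r\le a_0\}$ is therefore attained on the boundary, and by the choice of $A$, on $\{r=a_0\}$. We conclude using $w\le C$.
\end{proof}

We next construct a function with a milder pole and very negative energy. Set $\gamma=\frac{2n+1}{2n+2}$ and $v(a)=a^{-4n}\Vol B(x,a)$. The function $v$ is bounded and nonincreasing.

\begin{lemm}\label{lem:test}
There is a constant $\eps>0$ with the following property. Let $0<4a\le b\le1$, assume $v(a)-v(8b)\le\eps$, and set $m=\max(r,a)$. There is a $C^2$ function $\psi$ such that
\[
D\psi\ge(cm^{-2\gamma-2}-Cb^{-2\gamma-2})g,\qquad-Cm^{-2\gamma}\le\psi\le0,
\]
and $\psi\le-ca^{-2\gamma}$ on $B(x,a)$.
\end{lemm}

\begin{proof}
Let $\delta>0$ be small and let $\eps=\delta^{4n+1}$. Let $P_t$ be the heat semigroup. For $\tau\in[a,b]$, set $t=\delta^2\tau^2$ and $f_\tau=\tau^{-2}P_t(r^2)$. Laplacian comparison and the inequality $|\nabla P_tf|^2\le P_t|\nabla f|^2$ give
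\begin{equation}\label{heat1}
|\sqrt{f_\tau}-r/\tau|\le C\delta,\qquad\tau^2|\nabla f_\tau|^2\le4f_\tau.
\end{equation}
By Lemma~\ref{lem:comparison}, the form $8g-\tau^2Df_\tau$ is semipositive. Its trace is $4P_t\mu$, where $\mu$ is the positive measure $8n-\Delta r^2$. For almost all $\ell$, we have $\mu(B(x,\ell))=-2\ell^{4n+1}v'(\ell)$. Hence
\[
\mu(B(x,\ell))\le C\ell^{4n}(v(\ell)-v(2\ell))
\]
for all $\ell$. On $B(x,2\tau)$, the Gaussian upper bound for the heat kernel now gives $P_t\mu\le C\delta^{-4n}(\eps+e^{-c/\delta^2})\le C\delta$. Thus,
\begin{equation}\label{heat2}
\tau^2Df_\tau\ge(8-C\delta)g\quad\text{on }B(x,2\tau).
\end{equation}

Let $\chi(y)=\max(1-y,0)^3$ and
\[
\psi=-\int_a^b\tau^{-2\gamma}\chi(f_\tau)\,\frac{d\tau}\tau.
\]
The bounds on $\psi$ follow from \eqref{heat1}. Set $k(\tau)=-\chi'(r^2/\tau^2)\ge0$. Since $df*df\le|\nabla f|^2g$, the estimates \eqref{heat1} and \eqref{heat2} give
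\[
-\tau^2D(\chi(f_\tau))\ge\bigl(8k-2\tau k'-C\delta\,{\bf 1}_{r\le2\tau}\bigr)g.
\]
Integrating by parts in $\tau$, we obtain
\[
D\psi\ge\Bigl(4(1-\gamma)\int_a^b\tau^{-2\gamma-2}k\,\frac{d\tau}\tau-Cb^{-2\gamma-2}-C\delta m^{-2\gamma-2}\Bigr)g.
\]
As $k\ge1$ for $\tau\ge2m$, the lemma follows when $\delta$ is a small enough constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:geometry}]
Fix a small $b_0>0$ and define $b_{k+1}=b_k^{4n+4}/8$. For some $k\le C/\eps$, Lemma~\ref{lem:test} applies with $b=b_k$ and $a=b^{4n+4}$. For a small constant $c_1$, the function $\phi=c_1b^{2\gamma+2}\psi$ satisfies
\[
\rho g+D\phi\ge cb^{2\gamma+2}m^{-2\gamma-2}g,\qquad-Am^{-2}-C\le\phi\le0.
\]
Assume $s\le a$. By Lemma~\ref{lem:pole}, $w\le\phi+C$, hence $-\cJ(g)\le E(\phi)+C$. All the integrands in $E(\phi)$ are nonpositive. Keeping only the last one, on $B(x,a)$, we get
\[
E(\phi)\le-c\,b^{(2\gamma+2)(n+1)}a^{4n-2\gamma-n(2\gamma+2)}=-c\,b^{4n+3}a^{-1}\le-c/b_0.
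\]
The constants do not depend on $b_0$, so this is absurd when $b_0$ is small in terms of $n$ and $\Lambda$. Therefore $s>a$, and $a$ is bounded below in terms of $n$ and $\Lambda$.
\end{proof}

\section{The variation of the energy}\label{sec:variation}

We keep the hypotheses of Section~\ref{sec:periods} and write $d=2n$. For $t\in\cH^\circ$, let $\eta$ be a $g_t$-harmonic form whose class spans $t$ and satisfies $q(\eta)=-1$. It is invariant under the $I_i$, and $\int|\eta|^2=2n$. Write $\eta=g(\Phi\cdot,\cdot)$. Define a function $u$ on $X$ and a number $e(t)$ by
\begin{equation}\label{defe}
-\Delta u=|\eta|^2-2n,\qquad\int_Xu=0,\qquad e(t)=\frac14\int_X\bigl(|\nabla\Phi|^2+u|R|^2\bigr).
\end{equation}
The main result of this section is the following.

\begin{prop}\label{prop:ineq}
For the hyperbolic Laplacian on $M^\circ$, one has $\Delta\cJ+\cJ\le\rho^ne$.
\end{prop}

\subsection{Horizontal lifts}
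Let $\pi\colon\cM\to U$ be a smooth family of \hk\ structures on $X$, of arbitrary volumes.

\begin{lemm}\label{lem:lift}
Each vector field $v$ on $U$ has a unique lift $\hat v$ such that the relative forms $L_{\hat v}\omega_i$ are harmonic. Write $L_{\hat v}\omega_i\equiv a_i(v)\eta$ modulo $\omega_1,\omega_2,\omega_3$.

Assume that $U$ has a complex structure $I_1$ for which $[\sigma]$ is holomorphic. The induced almost complex structure on $\cM$ is then integrable, $\sigma$ is holomorphic, and the Chern curvature of the vertical bundle satisfies, for vertical $y$,
\begin{equation}\label{mixed}
F(\hat v,y)=-\tfrac12\nabla_{\kappa(v)y}\Phi,\qquad\text{where}\quad\kappa(v)=-a_1(I_1v)+\sum_{i=1}^3a_i(v)I_i.
\end{equation}
\end{lemm}

\begin{proof}
Take any lift, and subtract from the Lie derivatives of the $\omega_i$ their harmonic parts. We get an infinitesimal deformation $(\beta_i)$ of the \hk\ structure by exact forms. The form $\beta_2+i\beta_3$ has type $(2,0)+(1,1)$, so it is $d\iota_y\sigma$ for a real vector field $y$. After correcting the lift by $y$, we have $\beta_2=\beta_3=0$. Then $\beta_1$ is exact, primitive, and of type $(1,1)$, hence zero. Uniqueness holds because $X$ has no Killing fields.

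If $[\sigma]$ is holomorphic, the local Torelli theorem makes $\cM$ a holomorphic pullback of the Kuranishi family. For $v$ of type $(0,1)$, both $\hat v$ and any lift of type $(0,1)$ annihilate $\sigma$. Their difference $y$ satisfies $d\iota_y\sigma=0$, so $\iota_y\sigma=0$. Thus $\hat v$ has type $(0,1)$, which proves integrability.

In the rest of the proof, we neglect endomorphisms that are parallel along the fibers, since they do not contribute to \eqref{mixed}. The variation $\dot g=L_{\hat v}g$ corresponds to the endomorphism $-\sum a_i(v)I_i\Phi$. The Chern connection is
\[
\nabla_{\hat v}y=[\hat v,y]+\tfrac12\dot gy-\tfrac12a_1(I_1v)\Phi y,
\]
because this connection is metric and has the right $(0,1)$-part. By the variation formula for the Levi-Civita connection,
\[
2g(F(\hat v,y)z,z')=(\nabla_z\dot g)(y,z')-(\nabla_{z'}\dot g)(y,z)+a_1(I_1v)(\nabla_y\eta)(z,z').
\]
Since $\dot g(y,z)=-\sum a_i(v)\eta(I_iy,z)$ and $d\eta=0$, the first two terms add up to $-\sum a_i(v)(\nabla_{I_iy}\eta)(z,z')$.
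\end{proof}

We call the lifts $\hat v$ \emph{horizontal}. They commute with base change. They are unchanged when the triples $(\omega_i)$ are rescaled or rotated by functions on $U$. They therefore come from a connection on the local family of metrics over $\cH^\circ$.

\begin{lemm}\label{lem:plane}
Consider the holomorphic family over a small open subset of $\cH_h\cap\cH^\circ$, with $[\omega_1]=h$. Let $(v_2,v_3)$ be the orthonormal frame such that $a_j(v_k)=\delta_{jk}$, and let $dA$ be the hyperbolic area form.
\begin{enumerate}[{\rm(a)}]
\item The vertical part of $[\hat v_2,\hat v_3]$ is $-I_1\nabla u$.
\item If $\tilde\omega$ is a closed real $(1,1)$-form extending $\omega_1$ and $\pi_*\tilde\omega^{d+1}=0$, then
\[
\pi_*\bigl(-\ch_2(F)\wedge\tilde\omega^{d-1}\bigr)=\frac{(d-1)!}{4\pi^2}\,e\,dA.
\]
\end{enumerate}
\end{lemm}

\begin{proof}
Item (a) is a form of Schumacher's equation (\cite{Sc}). Horizontal lifts preserve $\omega_1$, so the vertical part of the bracket is $-I_1\nabla u'$ for some function $u'$ of mean zero. Choose the frame $([\omega_2],[\omega_3])$ to be parallel at the given point. Then $[v_2,v_3]$ vanishes there, and
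\[
d(du'\circ I_2)=L_{[\hat v_2,\hat v_3]}\omega_3=L_{\hat v_2}\eta+\text{const}\cdot\omega_2.
\]
Differentiating $\eta\wedge\omega_2^{d-1}=0$ shows that the $\omega_2$-trace of $L_{\hat v_2}\eta$ is $|\eta|^2$. Taking traces, we get $-\Delta u'=|\eta|^2+\text{const}$, so $u'=u$.

For (b), the lifts that are $\tilde\omega$-orthogonal to the fibers are also complex linear and preserve $\omega_1$. They differ from the horizontal lifts by fields $y$ such that both $y$ and $I_1y$ are Hamiltonian, and \eqref{orth} gives $y=0$. Then (a), $d\tilde\omega=0$, and the normalization imply $\tilde\omega=\omega_1+u\,dA$. If $\alpha$ is a real $(1,1)$-form whose vertical part $\alpha_V$ is primitive, we have
\[
\alpha^2\wedge\frac{\tilde\omega^{d-1}}{(d-1)!}=-\Bigl(u|\alpha_V|^2+2\sum_a\alpha(\hat v_2,e_a)^2\Bigr)\frac{\omega_1^d}{d!}\wedge dA.
\]
Now $\ch_2(F)=\frac1{8\pi^2}\sum\alpha^2$, where $\alpha$ runs over the components of $F$ in an orthonormal basis of $\mathfrak u(d)$. We have $\sum|\alpha_V|^2=\frac12|R|^2$, and we conclude with \eqref{mixed}.
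\end{proof}

\subsection{A hypercomplex total space}
Identify $H^2(X,\R)$ with the space of triples $\xi=(\alpha,\beta,\gamma)\in\R\times\C\times\R$, with $q(\xi)=|\beta|^2-\alpha\gamma$. For a quaternion $p=z+yj\in\HH$, with $z\in\C$ and $y\in\C^*$, set
\[
\mu_1i+\mu_2j+\mu_3k=\tfrac12(\alpha\,pi\bar p+\gamma i)+\Im(pi\beta).
\]
Explicitly,
\[
\mu_1=\tfrac12\bigl(\alpha(|z|^2-|y|^2)+\gamma\bigr)+\Re(\beta z),\qquad\mu_2+i\mu_3=-iy(\alpha z+\bar\beta).
\]
With $\mu_0=\mu_1+\alpha|y|^2$, one checks that
\[
\mu_1^2+\mu_2^2+\mu_3^2-\mu_0^2=|y|^2q(\xi).
\]
The classes $[\omega_i](p)$ that are $q$-dual to the linear forms $\mu_1,\mu_2,\mu_3$ are therefore orthogonal, of square $|y|^2$. Their orthogonal complement $t(p)$ is the point $(z,|y|)$ in the upper half-space model of $\cH$.

Given a point of $\cH^\circ$, we choose the identification so that it is $t(j)$, with the correct orientation. Over a neighborhood $U$ of $j$ in $\HH$, we get a family $\cM\to U$ of \hk\ structures, with metrics $|y|g_{t(p)}$.

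Endow $U$ with its Euclidean metric and with the left multiplications $I_1,I_2,I_3$ by $i,j,k$. The differential of $\mu_1i+\mu_2j+\mu_3k$ has the form $v\mapsto\Im(vb)$, with $b=i(\alpha\bar p+\beta)$. This has two consequences.

First, $[\omega_2+i\omega_3]$ is $I_1$-holomorphic, and likewise after cyclic permutations. By Lemma~\ref{lem:lift}, $\cM$ is hypercomplex.

Second, at each point of $U$, there is a basis $v_l=I_lv_0$, for $0\le l\le3$, with $a_i(v_l)=\delta_{il}$. Then $\kappa(v_0)=-1$ and $\kappa(v_l)=I_l$ for $l>0$. By \eqref{mixed}, the hypothesis of Lemma~\ref{lem:theta} holds. We obtain a closed semipositive Hermitian form $\tilde\Theta$ on $\cM$ that restricts to $\Theta$ on the fibers.

At $p=j$, for a suitable sign of $\eta$, this basis is $(-k,j,-i,1)$. We extend it to constant vector fields. At that point, $v_0$ is in the kernel of the differential of $p\mapsto t(p)$, so $[\hat v_0,\hat v_1]=0$ on the fiber. Lemma~\ref{lem:plane}(a) computes $[\hat v_2,\hat v_3]$. For any vector field $y$, we have $dd^c\phi(y,I_1y)=y^2\phi+(I_1y)^2\phi+d\phi(I_1[y,I_1y])$. Hence, on the fiber over $j$,
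\begin{equation}\label{hor}
D\phi(\hat v_0,\hat v_0)=\sum_{l=0}^3\hat v_l^2\phi+\langle\nabla u,\nabla\phi\rangle,\qquad\tilde\Theta(\hat v_0,\hat v_0)=\tfrac14|\nabla\Phi|^2.
\end{equation}

We compute mixed discriminants on $\cM$ with the orthogonal sum of the metrics of the fibers and of $U$. The associated top form is a multiple of $\sigma^n\wedge dz\wedge dy$, so it is holomorphic. Apply \eqref{ibp} to test functions pulled back from $U$. For closed Hermitian forms $S_i$ on $\cM$, we get the following identity between fiber integrals:
\begin{equation}\label{push}
\Delta_U\int_X\phi\,[S_1|_X,\dots,S_n|_X]=(n+1)\int_X[D\phi,S_1,\dots,S_n].
\end{equation}

\subsection{Proof of Proposition~\ref{prop:ineq}}
The fiberwise potentials \eqref{potential} define a smooth function $w$ on $\cM$. The Hermitian form $\Xi=\tilde\Theta-Dw$ is closed and restricts to $\rho g$ on the fibers.

We claim that horizontal and vertical vectors are $\Xi$-orthogonal. Let $v$ be a constant vector field on $U$. Since $\partial\Omega_\Xi=0$, the form $\partial(\iota_{\hat v}\Omega_\Xi|_X)$ is the $(2,0)$-part of $L_{\hat v^{1,0}}(\rho\sigma)$. The latter is harmonic, so both vanish, and $\iota_{\hat v}\Omega_\Xi|_X$ is $\partial$-exact. Set $\beta_v=\Xi(\hat v,\cdot)|_X$. Then $\iota_{\hat v}\Omega_\Xi|_X=2\beta_{I_2v}^{1,0}$, so each $\beta_v$ has the form $df_0+df_1\circ I_1$. As $\beta_v=\beta_{I_2v}\circ I_2$, it also has the form $df_2\circ I_2+df_3\circ I_3$. By \eqref{orth}, it is zero.

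Set $\zeta=\Xi(\hat v_0,\hat v_0)$. For any Hermitian form $S$, the claim gives
\begin{equation}\label{split}
(n+1)[S,\Xi^n]=\rho^nS(\hat v_0,\hat v_0)+\tfrac14\rho^{n-1}\zeta\tr_g(S|_X).
\end{equation}
Horizontal lifts multiply the Riemannian measure of the fibers by constants, so they preserve $\rho^n$ times this measure. Take $S_i=\Xi$ in \eqref{push} and use \eqref{hor} and \eqref{split}. On the fiber over $j$, we get
\[
\int_X\bigl(\rho\langle\nabla u,\nabla\phi\rangle+\zeta\Delta\phi\bigr)=0
\]
for all $\phi$. Thus $\zeta=\rho u+\zeta_0$ for a constant $\zeta_0$.

Next take $\phi=w$. Since $w$ has mean zero on every fiber, \eqref{push} gives $\int_X[\tilde\Theta,\Xi^n]=\int_X[\Xi^{n+1}]$. By \eqref{split}, this reads $e+n\zeta_0=(n+1)\zeta_0$. Hence $\zeta_0=e$ and $\int_X[\Xi^{n+1}]=\rho^ne$.

Finally, apply \eqref{push} to each term of $E(w)$. The sum telescopes, and since $\tilde\Theta\ge0$,
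\[
\Delta_UE(w)=\int_X[\tilde\Theta^{n+1}]-\int_X[\Xi^{n+1}]\ge-\rho^ne\qquad\text{at }p=j.
\]
Multiplying a metric by $|y|$ divides $\Theta$ and $w$ by $|y|$, and does not change the measures in the definition of $E$. So $E(w)=-|y|^{-1}\cJ(t(p))$. For a function $f$ of $(z,|y|)$, one has $\Delta_U(|y|^{-1}f)=|y|^{-3}(\Delta_{\cH}f+f)$. This proves the proposition.\qed

\medskip
We will also need a crude lower bound for $e$. The constant in it will not enter the final estimate.

\begin{lemm}\label{lem:below}
The function $e$ is bounded below on $M^\circ$ by a constant depending on $X$.
\end{lemm}

\begin{proof}
By \eqref{defe} and the lower bound for the Green function, $u\ge-C\diam(g_t)^2$. So it suffices to bound the diameters.

Choose a compact set of triples that maps onto $\Gamma\backslash G$. Its periods $[\sigma]$ are covered by finitely many relatively compact Kuranishi charts in $\mathfrak M$. For a dense set of triples, the Picard group is trivial. The manifold is then a fiber in one of these charts, and $[\omega_1]$ is a K\"ahler class in a fixed bounded set. The diameter of a Ricci-flat K\"ahler metric is bounded in terms of a reference K\"ahler form $\omega_0$ and of $\int\omega_1\wedge\omega_0^{d-1}$ (\cite[Theorem~3.1]{To}). The bound depends on $\omega_0$ only through its comparison with Euclidean metrics in a finite atlas, so it is uniform in our charts. We conclude by continuity.
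\end{proof}

\section{Subvarieties and Seshadri constants}\label{sec:seshadri}

\subsection{Volumes of subvarieties}
A torus in $X$ will mean a flat compact \hk\ torus of positive dimension with a triholomorphic isometric immersion into $X$.

\begin{lemm}\label{lem:flat}
The Levi-Civita connection of $X$ is not flat along any torus $A$ in $X$.
\end{lemm}

\begin{proof}
View the curvature as a $\bar\partial$-closed $(0,1)$-form $R$ with values in $\Sym^3\Omega_X$. Its Poisson square, with values in $\Sym^4\Omega_X$, is $\bar\partial$-exact (\cite{RW,Ka}). Its square for the alternating pairing $\langle\cdot,\cdot\rangle$ induced by $\sigma$ is a nonzero multiple of $\overline\Omega_\Theta$.

Assume that $T_X|_A$ is flat. The harmonic part $f$ of $R|_A$ is then parallel. Its Poisson square is parallel and exact, hence zero. By \eqref{potential}, $\langle f\wedge f\rangle$ is a nonzero multiple of $\bar\sigma|_A$.

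Evaluate $f$ on a basis of the $(0,1)$-vectors of a quaternionic line tangent to $A$. We get cubic forms $f',f''$ on a tangent space of $X$ with
\[
\{f',f''\}=0,\qquad\langle f',f''\rangle\ne0.
\]
The curvature is real for the quaternionic structure, and so is its parallel part. Hence the plane spanned by $f'$ and $f''$ is stable under that structure. The tensor
\[
S_{abcd}=(f'_{abk}f''_{cdl}-f''_{abk}f'_{cdl})\sigma^{kl}
\]
is therefore a multiple of a real tensor. It is nonzero, because $S_{abcd}\sigma^{ac}\sigma^{bd}=2\langle f',f''\rangle$. Full contraction by $\sigma$ is definite on real tensors of order $4$, so $S^{abcd}S_{abcd}\ne0$.

On the other hand, $S$ is symmetric in $(a,b)$, in $(c,d)$, and under the exchange of these pairs. The equation $\{f',f''\}=0$ thus reads $S_{abcd}+S_{acbd}+S_{adbc}=0$, and it gives
\[
S^{abcd}S_{abcd}=-2S^{abcd}S_{acbd}.
\]
The right side is a sum of contractions of four cubic forms along the edges of a tetrahedron. Order the vertices and orient the edges increasingly. Exchanging two consecutive vertices reverses exactly one edge, so this contraction is alternating in the four cubic forms. Since ours lie in a plane, it vanishes. This is a contradiction.
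\end{proof}

\begin{lemm}\label{lem:torus}
If $\Vol(X)=1$, every torus $A$ in $X$ has volume at least $c$.
\end{lemm}

\begin{proof}
Let $L=H_1(A,\Z)$, of rank $4m$, and let $\theta=c_2(X)|_A\in\bigwedge^4L^\vee$. As a constant form, $\theta$ is the average of the Chern form. It is thus invariant under the unit quaternions, and $|\theta|$ is at most $C$ times the mean of $\tr(\Theta|_A)$. By \eqref{potential}, this mean is $4m\rho$. So $|\theta|\le C$.

The restriction of $\theta$ to a quaternionic subtorus $A'\ne0$ is nonzero. Indeed, its product with the appropriate power of $\omega_1$ computes the $L^2$ norm of the curvature of $T_X|_{A'}$, and Lemma~\ref{lem:flat} applies.

We claim that $\theta$ is semistable for $\SL(L_\Q)$. Otherwise, by \cite[Corollary~3.5 and Theorem~4.2]{Ke}, some rational one-parameter subgroup drives $\theta$ to $0$, and its parabolic subgroup contains the stabilizer of $\theta$. Its highest weight space in $L_\R$ is then rational and stable under the unit quaternions. The highest weight is positive, so $\theta$ vanishes on this space, which we have just excluded.

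Fix finitely many homogeneous generators, with integral coefficients, of the ring of invariants of $\SL_{4m}$ on $4$-forms. One of them, say $P$, of degree $k>0$, does not vanish at $\theta$. A basis of $L$ is $\SL(L_\R)$-equivalent to an orthogonal basis whose vectors have length $\Vol(A)^{1/4m}$. Hence $1\le|P(\theta)|\le C(|\theta|\Vol(A)^{1/m})^k$.
\end{proof}

\begin{prop}\label{prop:volume}
Assume Theorem~\ref{thm:main} in dimensions less than $2n$. Let $X$ be a \hk\ manifold of dimension $2n$ with $b_2(X)\ge4$, very general in its deformation space. For any K\"ahler class of volume one, every subvariety $Z\subset X$ has volume at least $c$.
\end{prop}

\begin{proof}
We may assume $0<\dim Z<2n$. All Hodge classes on $X$ remain Hodge under deformation, so $Z$ is trianalytic (\cite{Ve1}). Its normalization is smooth, and its map to $X$ is a triholomorphic, totally geodesic immersion (\cite{Ve2}). By the decomposition theorem, the normalization is
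\[
(A\times Y_1\times\dots\times Y_l)/K.
\]
Here $A$ is a torus or a point, the $Y_i$ are irreducible \hk\ manifolds, and $K$ is a finite group containing no nontrivial pure translation of $A$.

Let $Y$ be one of the $Y_i$, of dimension $2m$. As $Y$ is totally geodesic, $\Theta_Y\le\Theta|_Y$. Integrating traces gives $\rho_Y\le\rho$, and \eqref{rho} for $Y$ gives $\Vol(Y)\ge c$.

The Fujiki relation for the class of $Y$ (\cite[1.11]{Hu1}) says that $\int_Y\alpha^{2m}$ is a positive multiple of $q_X(\alpha)^m$. So $H^2(X,\R)$ injects into $H^2(Y,\R)$, and $b_2(Y)\ge4$. By hypothesis, $Y$ belongs to one of finitely many deformation types. The kernel of the action of $\Aut(Y)$ on $H^2(Y,\Z)$ is finite and deformation invariant (\cite[Theorem~2.1]{HT}). By Minkowski's theorem, finite subgroups of $\Aut(Y)$ have order at most $C$.

By Minkowski's theorem again, a subgroup of bounded index of $K$ preserves each factor and acts on $A$ by translations. It embeds into $\prod\Aut(Y_i)$, so $|K|\le C$. We conclude with Lemma~\ref{lem:torus}.
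\end{proof}

\subsection{Seshadri constants}
We refer to \cite{La} for Seshadri constants and $\Q$-twisted bundles.

\begin{lemm}\label{lem:jets}
Let $\pi\colon Y\to B$ be a smooth proper morphism of relative dimension $d$ onto a smooth projective curve, with a section $s$. Let $N$ be a $\Q$-line bundle on $Y$. Assume that
\begin{enumerate}[{\rm(a)}]
\item the slopes of the quotients of $\pi_*\cO_Y(mN)$ are bounded below, independently of the sufficiently divisible integer $m$;
\item on a general fiber, $N$ is ample, with Seshadri constant at least $\eps$ at the point given by $s$.
\end{enumerate}
Then every quotient bundle $Q$ of $s^*\Omega_\pi$ satisfies
\[
\deg Q\ge-\frac{2(d+1)}\eps\deg s^*N-\deg s^*\Omega_\pi.
\]
\end{lemm}

\begin{proof}
Let $K$ be the kernel of $s^*\Omega_\pi\to Q$. Choose local relative coordinates along the section, some of whose differentials form a basis of $K$. Give these weight $2$, and the others weight $1$. The ideal $\mathfrak a_j$ generated by monomials of weight at least $j$ does not depend on the choices. The bundle $\cO_Y/\mathfrak a_j$ on $B$ is filtered with quotients $\Sym^aQ\otimes\Sym^bK$, for $a+2b<j$. Computing the barycenter of a simplex, we find that its slope is
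\[
\frac j{d+1}\Bigl(\deg Q+\frac12\deg K\Bigr)+o(j).
\]
Let $\eps'<\eps$ and $j=\lfloor\eps'm\rfloor$. The ideal $\mathfrak a_j$ contains the $j$th power of the ideal of the section. By (b), the map $\pi_*\cO_Y(mN)\to\cO_Y(mN)\otimes\cO_Y/\mathfrak a_j$ is thus generically surjective for $m\gg0$. By (a), the slope of its target is bounded below. Divide by $m$ and pass to the limit.
\end{proof}

Apply the lemma to products $X\times B$ and graphs of maps $B\to X$. If $K_X$ is trivial and all Seshadri constants of $H$ are at least $\eps$, we get that
\begin{equation}\label{nef}
\Omega_X\bigl\langle\tfrac{2(d+1)}\eps H\bigr\rangle\quad\text{is nef.}
\end{equation}
The next proof feeds this into the differentiation method of Demailly and Ein--Lazarsfeld--Nakamaye (\cite{De,ELN}).

\begin{prop}\label{prop:seshadri}
Let $H$ be an ample $\Q$-divisor on a \hk\ manifold $X$ of dimension $d$. Assume $H^p\cdot Z\ge1$ for all subvarieties $Z\subset X$ of dimension $p>0$. Then all Seshadri constants of $H$ are at least $c$.
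\end{prop}

\begin{proof}
Choose $\eps\in\Q$ such that the infimum of the Seshadri constants lies in $[\eps,2\eps)$. Let $x$ be a point where the constant is less than $2\eps$. Set $b=2d+4$ and $t=(2b+1)\eps$. We may assume $2t^d<1$.

For $k$ large and divisible, let $V$ be the space of sections of $kH$ that vanish to order at least $kt$ at $x$, and let $\mathfrak b_0$ be its base ideal. On a resolution of $\mathfrak b_0$, write the moving part of $V$ as $kN$. Counting conditions and using Fujita approximation, we may assume $N^d\ge H^d-2t^d$.

For $j\le k\eps$, let $\mathfrak b_j$ be the ideal generated by the derivatives of order at most $j$ of elements of $V$. We have $T_X\simeq\Omega_X$. By \eqref{nef} and Kodaira vanishing on the projectivized tangent bundle, the bundles $\Sym^iT_X\otimes\cO_X((2d+3)kH)$, for $i\le k\eps$, are $0$-regular with respect to a fixed very ample bundle when $k\gg0$. They are the graded pieces of the twisted sheaf of differential operators on $kH$. It follows that $\mathfrak b_j\otimes\cO_X(bkH)$ is globally generated.

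Let $Z_i$ be the zero set of $\mathfrak b_{ik\eps/d}$, for $0\le i\le d$. The ideal $\mathfrak b_{k\eps}$ has order at least $2bk\eps$ at $x$. If $x$ were isolated in $Z_d$, the Seshadri constant at $x$ would be at least $2\eps$. So $Z_d$ has positive dimension. Since $Z_d\subset\dots\subset Z_0\ne X$, two consecutive sets $Z_i$ and $Z_{i+1}$ have a common component $Z$, of some dimension $p>0$. The ideal $\mathfrak b=\mathfrak b_{ik\eps/d}$ has order at least $k\eps/d$ along $Z$.

On a common resolution, write the moving part of $\mathfrak b\otimes\cO_X(bkH)$ as $bkN'$. Since $\mathfrak b_0\subset\mathfrak b$, the nef divisors $N,N',H$ satisfy $N\le N'\le H$. Intersect $d-p$ general sections of $\mathfrak b\otimes\cO_X(bkH)$ with $p$ general very ample multiples of $H$. Count the isolated intersection points outside $Z_i$ and those on $Z$. The refined B\'ezout theorem (\cite[Chapter~12]{Fu}) gives
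\[
H^p\cdot N'^{\,d-p}+(H^p\cdot Z)\Bigl(\frac\eps{db}\Bigr)^{d-p}\le H^d.
\]
The first term is at least $N^d\ge H^d-2t^d$. Hence $1\le H^p\cdot Z\le C\eps^p$.
\end{proof}

\section{Families over compact curves}\label{sec:curves}

In this section, $\pi\colon\cX\to S$ is a smooth proper family of projective \hk\ manifolds of dimension $d$ over a smooth projective curve. We denote by $\fff$ the class of a fiber. The relative canonical bundle is the pullback of a line bundle on $S$, whose degree $\delta$ we assume to be positive.

We are given a $\pi$-semiample $\Q$-line bundle $H$ that is ample on the fibers over a dense Zariski open set $S^\circ$. Adding a multiple of $\fff$, we normalize it by
\[
H^{d+1}=0,
\]
and we set $v=H^d\cdot\fff$. Multiples of $H$ define a contraction $\cX\to\overline\cX$ onto a normal projective variety, which is an isomorphism over $S^\circ$. By Kawamata--Viehweg vanishing, the fibers of $\overline\cX\to S$ are normal.

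\subsection{An upper bound for the second Chern class}

\begin{prop}\label{prop:height}
Assume that all Seshadri constants of $H$ on some fiber are greater than $1$. Then $c_2(\Omega_\pi)\cdot H^{d-1}\le Cv^2\delta$.
\end{prop}

\begin{proof}
The hypothesis is Zariski open, so it holds on all but finitely many fibers. It implies $v\ge1$.

We use the following semipositivity theorem (\cite[Chapter~2]{Vi}, \cite{PT}), on a resolution of $\overline\cX$. If a line bundle $L$ is $\Q$-linearly equivalent to an effective $\Q$-divisor that is klt on the general fiber, then $\pi_*(K_{\overline\cX/S}\otimes L)$ is nef.

\emph{Step 1: the class $N=H+2v\delta\fff$ is nef.} Let $\nu_0$ be the smallest number such that $H+\nu_0\fff$ is nef on $\overline\cX$. Take rational numbers $\nu>\nu_0$, $s>0$, and $0<t<1/v$. As $(H+s\fff)^{d+1}>0$, Riemann--Roch gives an effective $\Q$-divisor $B$ in the class $H+s\fff$. On a general fiber, the Seshadri bound shows that the multiplicities of $B$ are at most $v$. So $tB$ is klt there.

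Fix $m>1$ such that $mH$ is a relatively very ample line bundle on $\overline\cX$. The line bundle
\[
L=mH+\lceil ts+(m-t)\nu\rceil\fff
\]
is the sum of $tB$ and an ample $\Q$-divisor. By semipositivity, $L+\delta\fff$ is nef, hence
\[
m\nu_0\le ts+(m-t)\nu+1+\delta.
\]
Letting $\nu\to\nu_0$, $s\to0$, and $t\to1/v$, we get $\nu_0\le v(1+\delta)\le2v\delta$.

\emph{Step 2: positivity of the cotangent bundle.} Set $P=2(d+1)N+\delta\fff$. Since $mN+\fff$ is ample on $\overline\cX$, the quotients of $\pi_*\cO(mN)$ have slope at least $-\delta-1$. After base change, Lemma~\ref{lem:jets} shows that $\Omega_\pi\langle P\rangle$ is nef on every curve that dominates $S$. By \eqref{nef}, it is also nef on all fibers outside a finite set.

Let $T$ be a general complete intersection surface in $\overline\cX$, cut out by large multiples of the ample class $N+s\fff$, with $s>0$. The image of the exceptional locus of $\cX\to\overline\cX$ has dimension at most $d-2$. So $T$ avoids it and is a smooth surface in $\cX$.

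The cotangent bundle of any fiber is semistable of degree zero for every K\"ahler class, hence also for $H$. Apply the Mehta--Ramanathan theorem on the finitely many remaining fibers of $\overline\cX$: the bundle $\Omega_\pi$ is nef on their intersections with $T$. Thus $\Omega_\pi\langle P\rangle|_T$ is nef.

\emph{Step 3: conclusion.} A nef $\Q$-twisted bundle on a surface satisfies $c_2\le c_1^2$. Since $P$ and $c_1(\Omega_\pi)=\delta\fff$ are nef, twisting by $P$ does not decrease $c_2$. Letting $s\to0$, we obtain
\[
c_2(\Omega_\pi)\cdot N^{d-1}\le(dP+\delta\fff)^2\cdot N^{d-1}\le Cv^2\delta,
\]
because $N^{d+1}=2(d+1)v^2\delta$ and $N^d\cdot\fff=v$. Finally, $c_2\cdot H^{d-2}\ge0$ on the fibers, so $c_2(\Omega_\pi)\cdot H^{d-1}\le c_2(\Omega_\pi)\cdot N^{d-1}$.
\end{proof}

\subsection{Comparison with the Ricci-flat metrics}
Let $\omega_0$ be a smooth closed $(1,1)$-form on $\cX$ in the class $H$, semipositive on the fibers. Since $H^{d+1}=0$, we can arrange $\pi_*\omega_0^{d+1}=0$. Over $S^\circ$, let $\tilde\omega=\omega_0+dd^c\phi$ be fiberwise Ricci-flat, with $\phi$ normalized on each fiber by
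\[
\sum_{j=0}^d\int\phi\,\tilde\omega^j\wedge\omega_0^{d-j}=0.
\]
Then $\pi_*\tilde\omega^{d+1}=0$. Let $F$ be the curvature of the induced metric on the vertical bundle.

\begin{lemm}\label{lem:donaldson}
Assume that $\theta=\pi_*(-\ch_2(F)\wedge\tilde\omega^{d-1})$ is bounded below by a smooth form on $S$. Then $\int_{S^\circ}\theta\le c_2(\Omega_\pi)\cdot H^{d-1}$.
\end{lemm}

\begin{proof}
The family is smooth, its holomorphic volume forms vary smoothly, and $\omega_0$ is fiberwise semipositive of fixed positive volume. By the uniform estimate for Monge--Amp\`ere equations in big semipositive classes (\cite[Theorem~A]{DGG}), the oscillation of $\phi$ on the fibers is bounded. By its normalization, $\phi$ is bounded.

Let $F_0$ be the curvature of a smooth metric on the vertical bundle over all of $\cX$. Set $\theta_0=\pi_*(-\ch_2(F_0)\wedge\omega_0^{d-1})$. Its integral is $c_2(\Omega_\pi)\cdot H^{d-1}$, since $c_1(\Omega_\pi)^2=0$. Let $\beta$ be the Bott--Chern form with $dd^c\beta=\ch_2(F_0)-\ch_2(F)$. On $S^\circ$, we have $\theta-\theta_0=dd^c\Psi$, where
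\[
\Psi=\pi_*(\beta\wedge\tilde\omega^{d-1})-\pi_*\Bigl(\phi\,\ch_2(F_0)\wedge\sum_{j=0}^{d-2}\tilde\omega^j\wedge\omega_0^{d-2-j}\Bigr).
\]
The second term is bounded, because $\phi$ is bounded and the positive forms in the sum have bounded mass on the fibers. Up to a positive factor, the first term is Donaldson's functional of the Ricci-flat metric relative to the reference metric. Hermite--Einstein metrics minimize this functional (\cite{Do}), so this term is nonpositive.

Thus $\Psi$ is bounded above, and $dd^c\Psi$ is bounded below. So $\Psi$ extends to a quasi-subharmonic function on $S$, and $dd^c\Psi$ has nonnegative mass at the punctures. Therefore $\int_{S^\circ}dd^c\Psi\le0$.
\end{proof}

\subsection{Shimura curves}
We return to the situation of Section~\ref{sec:periods}.

\begin{lemm}\label{lem:family}
For each Shimura curve $\Sigma_h$, there are a finite cover $S\to\Sigma_h$ and a family $(\cX,H)\to S$ as above, with that period map, such that $H$ is a positive multiple of $h$ on the fibers. One has $\delta=\frac n{2\pi}\int_SdA$.
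\end{lemm}

\begin{proof}
The moduli space of manifolds polarized by an integral multiple of $h$ is algebraic, with dominant quasi-finite period map (\cite[Section~8]{Ma}). This gives a polarized family over a Zariski open set $S^\circ$ in a finite cover $S$ of $\Sigma_h$.

Let $s\in S\smallsetminus S^\circ$. There is a point of $\mathfrak M$ with the corresponding period on which $h$ is nef. Indeed, reflections in prime exceptional divisors are monodromy operators and move $h$ into the closed movable cone (\cite[Section~6]{Ma}). A big class in that cone is nef on some birational \hk\ model (\cite{MZ}).

Pull back the Kuranishi family of this manifold to a disk around $s$. By the base-point-free theorem and Kawamata--Viehweg vanishing, the line bundle is relatively semiample. It is ample on very general fibers, hence on all fibers over a small punctured disk. There, by the Torelli theorem, the two polarized families are locally isomorphic. Their automorphism groups are finite, so they become isomorphic after a finite base change. We replace $S$ by a cover that is sufficiently ramified at these points, and glue.

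Finally, the relative canonical bundle is the pullback of $(H^{2,0})^{\otimes n}$, and $H^{2,0}$ is the canonical bundle of $\cH_h$. This gives $\delta$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

We argue by induction on $n$. For $n=1$, there are only K3 surfaces. Assume Theorem~\ref{thm:main} in dimensions less than $2n$.

\begin{proof}[Proof of Theorem~\ref{thm:mean}]
For a very general triple in $G$, Proposition~\ref{prop:volume} bounds from below, by some $c_0=c_0(n)$, the volumes of all subvarieties of $(X,I_1)$. The bound $c_0/2$ then holds for all triples in a neighborhood $\mathscr U$. Otherwise, Bishop's compactness theorem would give a nonzero limit cycle of volume at most $c_0/2$.

Choose a sequence of distinct closed $\SO^0(2,1)$-orbits in $\Gamma\backslash G$, lying over Shimura curves $\Sigma_{h_k}$. The group $\SO^0(2,1)$ is a maximal connected subgroup of $G$, of finite index in its normalizer. By the theorem of Mozes and Shah (\cite{MS}), the invariant probability measures on these orbits therefore converge to the Haar measure. In particular, for $k\gg0$, the orbits meet the image of $\mathscr U$.

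For such $k$, take the family given by Lemma~\ref{lem:family}. On some fiber over $S^\circ$, all subvarieties have $h_k$-volume at least $c_0/2$. By Proposition~\ref{prop:seshadri}, we can rescale $H$ so that it equals $\lambda h_k$ on the fibers, with $1\le\lambda\le C$, and has all its Seshadri constants greater than $1$ on that fiber. Then $v\le C$. By Lemmas~\ref{lem:plane}(b) and~\ref{lem:below}, the hypothesis of Lemma~\ref{lem:donaldson} holds. Together with Proposition~\ref{prop:height}, it gives
\[
\frac{(d-1)!\,\lambda^{d-1}}{4\pi^2}\int_{S^\circ}e\,dA\le c_2(\Omega_\pi)\cdot H^{d-1}\le C\delta.
\]
Hence the mean value of $e$ on $\Sigma_{h_k}$ is at most $C$.

The function $e$ is continuous and bounded below on $M^\circ$. Extended by a lower bound, it is lower semicontinuous on $M$. By equidistribution, it is integrable and
\begin{equation}\label{meane}
\int_Me\le C\Vol(M).
\end{equation}

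It remains to integrate Proposition~\ref{prop:ineq}. For $\eps>0$ and $\psi\in C^\infty_c(M^\circ)$, integration by parts gives
\[
\int\frac{\psi^2(\rho^ne-\cJ)}{1+\eps\cJ}\ge\int\Bigl(\frac{\eps\psi^2|\nabla\cJ|^2}{(1+\eps\cJ)^2}-\frac{2\psi\langle\nabla\psi,\nabla\cJ\rangle}{1+\eps\cJ}\Bigr)\ge-\frac1\eps\int|\nabla\psi|^2.
\]
The countable compact set $M\smallsetminus M^\circ$ has capacity zero. So we can let $\psi\to1$ almost everywhere, with $0\le\psi\le1$ and $\int|\nabla\psi|^2\to0$. Then let $\eps\to0$. We obtain $\int_M\cJ\le\rho^n\int_Me$, and we conclude with \eqref{rho} and \eqref{meane}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:known} and Meyer's theorem, we may assume that $b_2(X)=4$ and that $q_X$ is anisotropic. By Theorem~\ref{thm:mean}, some deformation of $X$ has a \hk\ metric of volume one with $\cJ\le C$. By Theorem~\ref{thm:geometry}, its diameter and curvature are bounded in terms of $n$. Cheeger's theorem (\cite{Ch}) leaves finitely many diffeomorphism types. Each of them supports finitely many deformation types of \hk\ structures (\cite[Theorem~2.1]{Hu2}). This completes the induction.
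\end{proof}

\begin{rema}
By Theorem~\ref{thm:geometry}, Conjecture~\ref{conj} would now follow from a bound on $\cJ$, in each dimension, for manifolds with $b_2=3$. Our bound comes from varying the metric, and gives no information in that case.
\end{rema}

\end{document}
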